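\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Submanifolds with Flat Normal Bundle and Prescribed Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\UU}{{\cal U}}
\newcommand{\half}{\tfrac12}

\begin{document}

\maketitle

\begin{abstract}
We show that every flat metric connection on the normal bundle of a closed
immersed submanifold of Euclidean space is the normal connection of a nearby
submanifold, find the critical H\"older exponent for the approximation, and
determine the closed manifolds which can be immersed with flat normal bundle.
\end{abstract}

\section{Introduction}

This paper concerns the global existence of submanifolds with flat normal
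bundle. To fix the setting, let
\[
   f : M^n \longrightarrow \R^{n+m}, \qquad m \ge 1,
\]
be a smooth immersion with normal bundle $N_f$. Differentiating a normal field
and taking the normal part defines a metric connection on $N_f$, and $f$ is said
to have \emph{flat normal bundle} if this connection has no curvature. By the
Ricci equation this means that the shape operators commute:
\[
   [A_\nu , A_{\nu'}] = 0 \qquad \hbox{for all normal vectors $\nu,\nu'$.}
\]
Parallel transport then gives a representation
\[
   \pi_1(M) \longrightarrow O(m),
\]
the normal holonomy. Hypersurfaces, isoparametric submanifolds and the
coordinate submanifolds of orthogonal coordinate systems all belong to this
class; see \cite{Terng}. The condition amounts to ${n\choose2}{m\choose2}$
second order equations for $m$ functions, and so is overdetermined when $n\ge3$
and $m\ge2$.

The local structure of these submanifolds is known. Ferapontov \cite{Fer} gave
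explicit formulas for those whose lines of curvature form a coordinate net, and
Dajczer, Florit and Tojeiro \cite{DFT} obtained all of them, locally, from
functions with commuting Hessians. These formulas do not say which closed
manifolds occur, in which regular homotopy classes, or with which holonomy.
There is an evident necessary condition, namely that $N_f$ be the bundle
associated with an orthogonal representation of $\pi_1(M)$. As far as we know,
it has been an open question whether there are others.

We shall prove that there are none. Any flat metric connection on $N_f$,
whatever its holonomy, becomes the normal connection after a $C^1$-small change
of $f$. In fact the change can be made small in $C^{1,\alpha}$ for
$\alpha<1/2$, but in general not for $\alpha>1/2$ (Theorem~\ref{main}). Thus the
equations obey an $h$-principle in the sense of Gromov \cite{Gromov}, with a
H\"older threshold of the kind studied for the isometric immersions of Nash
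\cite{Nash,CDS}. The main new ingredient is an explicit formula
which cuts off a system of functions with commuting Hessians without destroying
the commutation (Proposition~\ref{cutoff}).

\section{A Matrix Contact System}

A hypersurface is described locally by one function $\varphi$ of a variable $y$
and its gradient $G$, related by the contact equation $d\varphi=G^Tdy$. In
higher codimension the same role is played by the equations
\begin{equation}
   dZ = X^T dX, \qquad Z+Z^T = X^TX ,
   \label{contact}
\end{equation}
where $X$ and $Z$ are smooth functions on a manifold, with values in the
$k\times r$ and $r\times r$ matrices respectively. Take $r=m+1$, single out the
first column, and write
\[
   X=(y,\;G), \qquad
   Z=\begin{pmatrix} \half|y|^2 & y^TG-\varphi^T\\ \varphi&\Omega\end{pmatrix}.
\]
Then (\ref{contact}) is equivalent to
\begin{equation}
   d\varphi=G^Tdy, \qquad d\Omega=G^TdG, \qquad \Omega+\Omega^T=G^TG .
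   \label{system}
\end{equation}
If $y$ is a coordinate system, the columns of $G$ are the gradients of the
components of $\varphi$, and $G^TdG$ is closed exactly when their Hessians
commute. This is the description of the generic solutions of (\ref{contact})
given by Carlson and Toledo \cite{CT}, whose form of the equations we use.

On the geometric side, a map $F$ to $\R^{k+m}$ with a parallel orthonormal
normal frame, written as a $(k+m)\times m$ matrix $\nu$, is a solution of
\begin{equation}
   \nu^T\nu=1, \qquad \nu^Td\nu=0, \qquad \nu^TdF=0 .
   \label{frame}
\end{equation}
Here and below $1$ denotes an identity matrix. An immersion has flat normal
bundle if and only if such frames exist locally. Our main result is the
following.

\begin{theorem}\label{main}
Let $f:M^n\to\R^{n+m}$ be a smooth immersion of a closed manifold.

{\rm (a)} Let $\nabla$ be any flat metric connection on $N_f$. Then there are
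smooth immersions $f_i$ which converge to $f$ in $C^{1,\alpha}$ for every
$\alpha<1/2$, and bundle isometries $N_f\to N_{f_i}$ which converge uniformly to
the identity and carry $\nabla$ to the normal connection of $f_i$.

{\rm (b)} If $f$ is a limit in $C^{1,\alpha}$, for some $\alpha>1/2$, of smooth
immersions with flat normal bundle, then $f$ has flat normal bundle.
\end{theorem}

\noindent
We shall obtain $f_i$ by smoothing a fine inscribed polyhedron, first along its
faces of codimension one, then along those of codimension two, and so on. Each
step is carried out on the system (\ref{system}), so we need the passage between
(\ref{system}) and (\ref{frame}), which is due to \cite{Fer,DFT}.

Write a vector of $\R^k\times\R^m$ as $(a',a'')$, and split $F$ and $\nu$ in the
same way. For arbitrary functions $y,G,\varphi,\Omega$ such that
$P=\Omega+\half$ is invertible, set
\begin{equation}
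   F'=y-GP^{-1}\varphi,\quad F''=-P^{-1}\varphi,\quad
   \nu'=GP^{-1},\quad \nu''=P^{-1}-1 .
   \label{up}
\end{equation}
The inverse substitution is
\begin{equation}
   P=(1+\nu'')^{-1},\quad G=\nu'P,\quad \varphi=-PF'',\quad y=F'-GF'' .
   \label{down}
\end{equation}
Since $\nu P$ has the blocks $G$ and $1-P$, we find
\[
   P^T(\nu^T\nu-1)P=G^TG-\Omega-\Omega^T .
\]
When this vanishes we have $G^TG=P+P^T-1$, and hence
\begin{align*}
   P^T(\nu^Td\nu)P&=G^TdG-d\Omega,\\
   P^T(\nu^TdF)&=(G^Tdy-d\varphi)+(G^TdG-d\Omega)F'' .
\end{align*}
For a solution of (\ref{system}) the matrix $P$ is always invertible, because
$P+P^T$ is positive definite. This proves:

\begin{lemma}\label{corr}
The formulas {\rm(\ref{up})} and {\rm(\ref{down})} give a one-to-one
correspondence between solutions of {\rm(\ref{system})} and those solutions of
{\rm(\ref{frame})} for which $1+\nu''$ is invertible.
\end{lemma}

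\noindent
The trivial solution $(y,0,0,0)$ corresponds to the plane $F=(y,0)$ with its
standard frame $\nu=(0,1)$. The advantage of (\ref{system}) over (\ref{frame})
is that it is invariant under the scaling
\begin{equation}
   (y,G,\varphi,\Omega)\mapsto(y,sG,s\varphi,s^2\Omega).
   \label{scaling}
\end{equation}

\section{Operations on solutions}

We need four ways of producing new solutions of (\ref{contact}). Two are
obvious: we may replace $(X,Z)$ by $(XL,L^TZL)$ for a constant matrix $L$ of any
shape, and we may add a constant skew-symmetric matrix to $Z$.

The third is the Schur complement, a form of the vectorial Ribaucour
transformation of \cite{LM,DFT}. Divide the column indices into two sets $I$ and
$J$, suppose that the block $Q=Z_{JJ}$ is invertible, and put
\begin{equation}
   \tilde X=X_I-X_JQ^{-1}Z_{JI},\qquad
   \tilde Z=Z_{II}-Z_{IJ}Q^{-1}Z_{JI}.
   \label{schur}
\end{equation}
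Let $R=1-X_JQ^{-1}X_J^T$. From $dQ=X_J^TdX_J$ and $dZ_{JI}=X_J^TdX_I$ we get
\[
   d\tilde X=R\,(dX_I-dX_JQ^{-1}Z_{JI}),
\]
while $X_J^TX_I=Z_{JI}+Z_{IJ}^T$ and $X_J^TX_J=Q+Q^T$ give
\[
   \tilde X^TR=X_I^T-Z_{IJ}Q^{-1}X_J^T .
\]
Therefore
\[
   \tilde X^Td\tilde X=(X_I^T-Z_{IJ}Q^{-1}X_J^T)(dX_I-dX_JQ^{-1}Z_{JI})=d\tilde Z .
\]
Moreover $\tilde X=XL$ and $\tilde Z=L^TZL$, where $L$ is the variable matrix
with blocks $1$ and $-Q^{-1}Z_{JI}$. Hence
$\tilde Z+\tilde Z^T=\tilde X^T\tilde X$, and we have:

\begin{lemma}\label{pivot}
If $(X,Z)$ solves {\rm(\ref{contact})}, then so does the pair
{\rm(\ref{schur})}.
\end{lemma}

The fourth operation adjoins arbitrary functions of one variable. Such functions
give the flexible solutions in \cite{CT}, where the variable is a Euclidean
coordinate. We need it to be the distance from a curved hypersurface.

\begin{definition}
A \emph{ruling} of a solution of {\rm(\ref{system})} consists of a function $t$
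and a map $\xi$ to the unit sphere of $\R^k$ such that
\[
   \xi^Tdy=dt,\qquad \xi^TdG=0 .
\]
\end{definition}

\noindent
Given a ruling and a vector-valued function $g(t)$ which vanishes for $t\le0$,
let $\Gamma(t)=\int_0^t\dot g\,\ddot g^{\,T}$, and set
\begin{equation}
   X=(y,\;G,\;\xi\dot g^T),\qquad
   Z=\begin{pmatrix}
      \half|y|^2& y^TG-\varphi^T& (y^T\xi)\dot g^T-g^T\\
      \varphi&\Omega&G^T\xi\,\dot g^T\\
      g&0&\Gamma
   \end{pmatrix}.
   \label{adjoin}
\end{equation}
Then $Z+Z^T=X^TX$. The last block row of $dZ=X^TdX$ holds by the definition of a
ruling and because $\xi^Td\xi=0$. The last block column then follows by
differentiating $Z+Z^T=X^TX$. Thus (\ref{adjoin}) solves (\ref{contact}).

Rulings can be recognized on the geometric side. Let $(F,\nu)$ be an immersion
with a frame as in Lemma~\ref{corr}, and let $t$ be a function whose gradient
$v$, for the induced metric, has length one and satisfies $d\nu(v)=0$. Then
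$dG(v)=0$ by (\ref{down}). Put $\xi=dy(v)$. The exterior derivative of
$d\varphi=G^Tdy$, contracted with $v$, gives $\xi^TdG=0$. Next let
$\lambda(a)=a'-Ga''$. If $a$ is orthogonal to $\nu$, then
$G^Ta'=-(1-P)^Ta''$, and so
\[
   |\lambda(a)|^2=|a'|^2+2a''^T(1-P^T)a''+a''^T(P+P^T-1)a''=|a|^2 .
\]
Since $dy=\lambda(dF)-dG\,F''$, we have $\xi=\lambda(dF(v))$. It follows that
$|\xi|=1$ and $\xi^Tdy=\langle dF(v),dF\rangle=dt$. In other words:

\begin{lemma}\label{ruling}
Let $t$ be a function on a framed immersion as in Lemma~\ref{corr}. If its
gradient $v$ has length one and $d\nu(v)=0$, then $(t,dy(v))$ is a ruling of the
corresponding solution of {\rm(\ref{system})}.
\end{lemma}

\section{The cut-off construction}

We now join any ruled solution of (\ref{system}) to the trivial one. Since
uniformity will matter, call a family of functions \emph{bounded} if the
functions and their derivatives of each order are bounded uniformly over the
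family. Suppose that $y,G,\varphi,\Omega,t,\xi$ range over a bounded family, and
fix $\delta>0$.

Choose disjoint intervals $I_1,\dots,I_m$ in $(\delta/4,\delta/2)$, and
functions $p_\beta,q_\beta$ with compact support in $I_\beta$ such that
$\int\dot p_\beta\,\ddot q_\beta=1$. Form the solution (\ref{adjoin}) with
$g=(p,q)$. The blocks of $\Gamma$ vanish for $t\le\delta/4$, while
\begin{equation}
   \Gamma_{pp}=\Gamma_{qq}=0,\qquad \Gamma_{pq}=1,\qquad \Gamma_{qp}=-1
   \qquad\hbox{for $t\ge\delta/2$.}
   \label{area}
\end{equation}
For $\mu>0$ pass, by a constant matrix $L$, to the solution with columns
\[
   X_0=y,\qquad X_a=G+\mu^{-1}\xi\dot p^T,\qquad X_b=G,\qquad X_c=\mu\,\xi\dot q^T,
\]
and then add $1$ to the block $Z_{bc}$ and $-1$ to the block $Z_{cb}$. We shall
take the Schur complement with $I=(0,a)$ and $J=(b,c)$. The block to be inverted
is
\[
   Q=\begin{pmatrix}\Omega&1+\mu\,G^T\xi\dot q^T\\-1&\mu^2\Gamma_{qq}\end{pmatrix}.
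\]
At $\mu=0$ it has the value $Q_0$, where
\[
   Q_0=\begin{pmatrix}\Omega&1\\-1&0\end{pmatrix},\qquad
   Q_0^{-1}=\begin{pmatrix}0&-1\\1&\Omega\end{pmatrix}.
\]
So $Q^{-1}$ exists and is bounded for small $\mu$, and Lemma~\ref{pivot} yields
a solution $(y_\mu,G_\mu,\varphi_\mu,\Omega_\mu)$ of (\ref{system}). Its first
component is
\[
   y_\mu=y-\bigl(G,\;\mu\,\xi\dot q^T\bigr)\,Q^{-1}
         \begin{pmatrix}\varphi\\ \mu q\end{pmatrix}.
\]
This expression is smooth in $\mu$, and it equals $y$ at $\mu=0$ because the
upper left block of $Q_0^{-1}$ is zero. For the same reason $y_\mu=y$ wherever
$t\le\delta/4$ or $t\ge\delta/2$, since there $Q=Q_0$ and $q=\dot q=0$.

Consider the other components for $t\le\delta/4$. There $X_a=G$,
$Z_{a0}=\varphi$ and $Z_{aa}=\Omega$, while $X_c$, $Z_{c0}$, $Z_{ac}$ and
$Z_{ca}$ vanish. The corrections in (\ref{schur}) therefore involve only the
upper left block of $Q_0^{-1}$, and we recover the given solution.

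For $t\ge\delta/2$ we still have $X_a=G$, $Z_{a0}=\varphi$ and $Z_{aa}=\Omega$,
but now (\ref{area}) gives
\[
   Z_{aJ}=(\Omega,\;1),\qquad Z_{Ja}=\begin{pmatrix}\Omega\\-1\end{pmatrix}.
\]
These are the first block row and the first block column of $Q$. Consequently
\[
   G_\mu=G-G=0,\qquad \varphi_\mu=\varphi-\varphi=0,\qquad
   \Omega_\mu=\Omega-\Omega=0 .
\]
We record what has been proved.

\begin{proposition}\label{cutoff}
Let $(y,G,\varphi,\Omega)$, with its ruling $(t,\xi)$, range over a bounded
family of solutions of {\rm(\ref{system})}, and let $\delta>0$. For all
sufficiently small $\mu>0$ there are solutions
$(y_\mu,G_\mu,\varphi_\mu,\Omega_\mu)$ which agree with the given ones for
$t\le\delta/4$ and with $(y,0,0,0)$ for $t\ge\delta/2$. For fixed $\mu$ they form
a bounded family. As $\mu\to0$, $y_\mu-y$ tends to zero with all its
derivatives, uniformly over the family.
\end{proposition}

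\noindent
Note that $\Omega$ is cut off together with $\varphi$. Its skew-symmetric part
records the rotation of the normal frame, and this is what will allow us to
prescribe the holonomy.

\section{Smoothing a polyhedron}

Let $f$ and $\nabla$ be as in Theorem~\ref{main}(a). The normal exponential map
immerses a neighborhood $\UU$ of the zero section of $N_f$ in $\R^{n+m}$. We give
$\UU$ the induced flat metric and regard $M$ as a submanifold of $\UU$. Let $E$
be the pullback to $\UU$ of the flat bundle $(N_f,\nabla)$. A \emph{framed
submanifold} will be an $n$-dimensional submanifold $\Sigma\subset\UU$ together
with an isometry from $E|_\Sigma$ to its normal bundle which preserves the
connections. In terms of a local parallel orthonormal basis of $E$, this is a
frame $\nu$ satisfying (\ref{frame}).

For arbitrarily small $\varepsilon$ there is a simplicial polyhedron
$K\subset\UU$, with vertices on $M$, which projects homeomorphically onto $M$
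and whose simplices have diameters at most $\varepsilon$ and altitudes at least
$c\,\varepsilon$. Here $c>0$ does not depend on $\varepsilon$. To obtain $K$,
subdivide a smooth triangulation by the method of Freudenthal \cite{Freud},
which produces only finitely many shapes, and take the secant approximation
\cite[\S\S8--9]{Munkres}.

From now on we multiply all lengths by $1/\varepsilon$ and put
$s=\sqrt\varepsilon$. We write $h=O(s^l)$ if $h/s^l$ belongs to a bounded family,
independent of $\varepsilon$ and of the position in $\UU$. At a point of $M$
choose Euclidean coordinates in which $\R^n$ is tangent to $M$ and the last $m$
axes are the values of a local parallel orthonormal basis of $E$. Call these
coordinates \emph{adapted}, and also any which differ from them by a rigid
motion of size $O(s^2)$. On a ball of fixed radius, both $M$ and the simplices
of $K$ are then $O(s^2)$-close to $\R^n$ in position and in direction. A framed
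submanifold will be called \emph{small} if it is the graph of a section of $N_f$
over an open subset of $M$, and if in adapted coordinates it is locally the
graph of a function $u$ with
\begin{equation}
   u=O(s),\qquad \nu'=O(s),\qquad \nu''=1+O(s^2).
   \label{small}
\end{equation}
This does not depend on the choice of adapted coordinates.

The barycentric coordinates of $K$ are uniformly Lipschitz. Hence there is a
constant $\Lambda$ such that disjoint simplices are at distance at least
$1/\Lambda$, and such that simplices $\sigma,\tau$ which meet satisfy
\begin{equation}
   d(x,\sigma\cap\tau)\le\Lambda\bigl(d(x,\sigma)+d(x,\tau)\bigr).
   \label{separation}
\end{equation}
Fix $\eta>0$, small in terms of $\Lambda$ and $n$, and define the widths
\[
   w_j=\eta^{\,n+1-j},\qquad 0\le j\le n+1 .
\]
The constants below may depend on $\eta$, but not on $\varepsilon$, which is
chosen last. Let $K^j$ be the union of the simplices of dimension at most $n-j$,
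that is, of codimension at least $j$, and put
\[
   \UU_k=\{\,x\in\UU \mid d(x,K^{k+1})>w_{k+1}/4\,\}.
\]
Since $K^{n+1}$ is empty, $\UU_n=\UU$.

\begin{proposition}\label{smoothing}
For $0\le k\le n$ and small $\varepsilon$ there is a small framed submanifold
$\Sigma_k$, closed in $\UU_k$, with the following properties.

{\rm (i)} Its projection to $M$ contains all points at distance at least
$w_{k+1}/3$ from $K^{k+1}$.

{\rm (ii)} Each $x\in\Sigma_k$ lies within $2w_j$ of a simplex $\tau$ of some
codimension $j\le k$ such that, near $x$, $\Sigma_k$ and its frame are invariant
under the translations parallel to $\tau$.
\end{proposition}

\noindent
The proof is by induction on $k$ and occupies the rest of this section. We take
$\Sigma_0=K\cap\UU_0$. To frame an $n$-simplex, take a parallel basis of $E$,
evaluate it at one of the vertices, project it to the normal space of the
simplex, and orthonormalize by the polar decomposition. The resulting constant
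frame satisfies (\ref{small}), and the recipe commutes with orthogonal changes
of the basis.

Suppose now that $\Sigma_{k-1}$ has been constructed, and let $\sigma$ be a
simplex of codimension $k$. Choose adapted coordinates $\R^{n-k}\times V$, with
$V=\R^k\times\R^m$, in which $\sigma\subset\R^{n-k}\times0$. Let $\sigma^\circ$
be the convex set of points of $\sigma$ at distance more than $w_{k+1}/8$ from
$\partial\sigma$, and consider the tube
\[
   B_\sigma=\sigma^\circ\times\{\,z\in V\mid |z|<w_k\,\}.
\]
If a simplex $\tau$ comes within $2w_k$ of a point of $B_\sigma$, then by
(\ref{separation}) that point is within $3\Lambda w_k<w_{k+1}/8$ of
$\sigma\cap\tau$. Hence $\tau$ contains $\sigma$. In particular the tubes of
different simplices of codimension $k$ are disjoint. It also follows, by (ii),
that $\Sigma_{k-1}$ and its frame are locally invariant along $\sigma$ in
$B_\sigma$. By (i) and (\ref{small}), the part of $\Sigma_{k-1}\cap B_\sigma$ over
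the annulus $0.4\,w_k<|z'|<0.9\,w_k$ of $\R^k$ is therefore a product
\[
   \sigma^\circ\times S ,
\]
where $S\subset V$ is a framed graph over that annulus which satisfies
(\ref{small}). Our task is to fill the hole in $S$, and for this we need a
ruling.

Each simplex $\tau$ which properly contains $\sigma$ projects to $V$ and
generates there a convex cone $C_\tau$. Let $V_\tau$ be its span and $\pi_\tau$
the orthogonal projection on $V_\tau$. Near the barycenter of $\sigma$ the
polyhedron is a product, so these cones, together with $C_\sigma=\{0\}$, also
satisfy (\ref{separation}).

\begin{lemma}\label{sphere}
There is a star-shaped smooth closed hypersurface $H\subset V$, contained in the
shell $0.45\,w_k<|z|<0.55\,w_k$ and belonging to a bounded family of radial
graphs, with the following property. If $\tau\supsetneq\sigma$ has codimension
$j$, then at every point of $H$ within $3w_j$ of $C_\tau$ the normal of $H$ lies
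in $V_\tau$.
\end{lemma}

\noindent
To prove this, rescale so that $w_k=1$. We modify the function $\rho=|z|$ on the
shell $1/4<|z|<1$, which we allow to shrink by at most $6\eta$ at each step. Let
$\theta$ be a smooth function equal to $1$ on $[0,4]$ and to $0$ on
$[5,\infty)$. For $j=k-1,\dots,0$ in turn, and for each $\tau$ of codimension
$j$, add to $\rho$ the correction
\begin{equation}
   \theta\bigl(d(z,V_\tau)/w_j\bigr)\,\bigl(\rho(\pi_\tau z)-\rho(z)\bigr)
   \quad\hbox{on } D_\tau=\{\,d(z,C_\tau)<6w_j\,\}.
   \label{correction}
\end{equation}
Assume that before step $j$ we have $\nabla\rho\in V_{\tau'}$ within $\kappa w_i$
of $C_{\tau'}$, for all $\tau'$ of codimension $i$ with $j<i<k$, where
$3.5\le\kappa\le4$. If such a $\tau'$ is a face of $\tau$, then
(\ref{correction}) vanishes within $(\kappa-6\eta)w_i$ of $C_{\tau'}$. Indeed,
the segment from $z$ to $\pi_\tau z$ is orthogonal to $V_{\tau'}$ and shorter
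than $6\eta w_i$. This has three consequences.

First, (\ref{correction}) extends smoothly by zero. Near the proper faces of
$C_\tau$ it vanishes, and elsewhere in $D_\tau$ we have
$d(z,V_\tau)=d(z,C_\tau)$. Second, the corrections of one step do not interfere
with each other. By (\ref{separation}), a point in two of the sets $D_\tau$ is
within $12\Lambda w_j$ of a common proper face. This face is not the vertex,
since we are in the shell, and so both corrections vanish at the point. Third,
the assumption persists with $\kappa-6\eta$ in place of $\kappa$. For let
$z\in D_\tau$ be within $(\kappa-6\eta)w_i$ of $C_{\tau'}$, where $\tau'$ is not
a face of $\tau$. Then $z$ is within $10\Lambda w_i$ of $C_{\tau\cap\tau'}$,
whose codimension exceeds $i$, and again the correction vanishes at $z$.

After step $j$ the new $\rho$ factors through $\pi_\tau$ within $4w_j$ of
$C_\tau$. Starting from $\kappa=4$, we thus end with $\nabla\rho\in V_\tau$ within
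$3w_j$ of $C_\tau$ for every $\tau$. Each step multiplies the Lipschitz constant
of $\rho$ by a factor independent of $\eta$. Moreover the operator $z\cdot\nabla$
commutes with composition with $\pi_\tau$, and applied to the first factor of
(\ref{correction}) it gives a function bounded independently of $\eta$. Hence
$\rho$ and $z\cdot\nabla\rho$ differ from $|z|$ by at most $C\eta$, with $C$
depending only on $n$. The higher derivatives of $\rho$ are bounded in terms of
$\eta$. So $H=\{\rho=1/2\}$ has the required properties, and the lemma is
proved.

Let $t$ be the signed distance from $H$ in $V$, positive on the inside. There is
a $\delta<w_0/100$, independent of $\varepsilon$ and $\sigma$, such that $t$ is
smooth and belongs to a bounded family on $\{|t|<\delta\}$. Take a point $z$ of
the collar $S_\delta=S\cap\{|t|<\delta\}$, and let $\tau\supsetneq\sigma$ be a
simplex provided by (ii). The point of $H$ nearest to $z$ is within $3w_j$ of
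$C_\tau$, so $\nabla t(z)\in V_\tau$. By the invariance along $\tau$, this unit
vector is tangent to $S$ and annihilates $d\nu$. Lemma~\ref{ruling} therefore
applies to $t$ on $S_\delta$.

Let $F$ be the inclusion of $S_\delta$ and let $(y,G,\varphi,\Omega)$ be given by
(\ref{down}). From (\ref{small}) we get
\[
   G=O(s),\qquad \varphi=O(s),\qquad \Omega=O(s^2),\qquad y=F'+O(s^2).
\]
Thus the solutions $(y,G/s,\varphi/s,\Omega/s^2)$, with their rulings, form a
bounded family. Apply Proposition~\ref{cutoff} to it, scale back by
(\ref{scaling}), and use (\ref{up}). The result is a solution
$(\tilde F,\tilde\nu)$ of (\ref{frame}) on $S_\delta$ with
\[
   \tilde F'=y_\mu+O(s^2),\quad \tilde F''=O(s),\quad
   \tilde\nu'=O(s),\quad \tilde\nu''=1+O(s^2).
\]
It agrees with $(F,\nu)$ for $t\le\delta/4$, and for $t\ge\delta/2$ it takes
values in the plane $\R^k$ and has the standard frame.

Now $F'$ embeds $S_\delta$ as a collar, of uniform width, of a star-shaped
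hypersurface of $\R^k$. Choose $\mu$, independently of $\varepsilon$ and
$\sigma$, so that $y_\mu$ is sufficiently $C^1$-close to $y$. Then for small
$\varepsilon$ the map $\tilde F'$ also embeds $S\cap\{|t|\le3\delta/4\}$, with
uniformly invertible differential. We complete $\tilde F$ by the flat disc of
$\R^k$ which its inner boundary encloses, and give this disc the standard frame.
In this way we obtain a framed graph $\tilde S$ over the ball $|z'|<0.9\,w_k$. It
satisfies (\ref{small}) and agrees with $S$ for $|z'|\ge0.6\,w_k$.

To define $\Sigma_k$, replace the part of $\Sigma_{k-1}\cap B_\sigma$ over this
ball by $\sigma^\circ\times\tilde S$, for each $\sigma$ of codimension $k$, and
intersect with $\UU_k$. The ends of the tubes cause no difficulty: they are
within $w_{k+1}/8+w_k$ of $K^{k+1}$, hence outside the closure of $\UU_k$. The
points of $\UU_k$ which are not in $\UU_{k-1}$ lie in the tubes, in the region
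$|z|\le w_k/4$ which we have just filled. So $\Sigma_k$ is a small framed
submanifold, closed in $\UU_k$, and it satisfies (i). Property (ii) holds with
$\tau=\sigma$ in $B_\sigma$, and is inherited from $\Sigma_{k-1}$ elsewhere. This
completes the proof of Proposition~\ref{smoothing}.

\section{Existence results}

The submanifold $\Sigma_n$ is the graph of a section of $N_f$ over all of $M$, so
it defines a smooth immersion $f_\varepsilon$ of $M$ in $\R^{n+m}$. Its frame is
an isometry $N_f\to N_{f_\varepsilon}$ which carries $\nabla$ to the normal
connection and which, by (\ref{small}), is $O(s)$-close to the identity. In the
original scale (\ref{small}) gives
\[
   \|f_\varepsilon-f\|_{C^1}\le C\varepsilon^{1/2},\qquad
   \|f_\varepsilon-f\|_{C^2}\le C\varepsilon^{-1/2}.
\]
By interpolation
$\|f_\varepsilon-f\|_{C^{1,\alpha}}\le C\varepsilon^{1/2-\alpha}$, which proves
part (a) of Theorem~\ref{main}.

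For part (b), let $f_i\to f$ in $C^{1,\alpha}$, and let $\Pi_i$ and $\Pi$ be the
orthogonal projections on the normal spaces. Then $\Pi_i\to\Pi$ in $C^\alpha$.
Along a smooth curve, a parallel normal field $\zeta$ of $f_i$ satisfies
\[
   d\zeta=(d\Pi_i)\,\zeta .
\]
We use the continuity theorem of Young and Lyons \cite{Lyons}: if $\alpha>1/2$
and $\Phi$ is smooth with bounded derivatives, the solution of
$d\zeta=\Phi(\zeta)\,dY$ on a compact interval depends continuously, in the
uniform norm, on its initial value and on the path $Y\in C^\alpha$. Since
$|\zeta|$ is constant in our case, the linear coefficient can be cut off, and the
theorem applies. Hence the normal holonomy of $f$ around a contractible loop is
the limit of those of the $f_i$, which are trivial. So $f$ has flat normal
bundle, and Theorem~\ref{main} is proved.

Immersions which are sufficiently $C^1$-close are regularly homotopic, and
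embeddings which are sufficiently $C^1$-close are isotopic. Since regularly
homotopic immersions have isomorphic normal bundles, we obtain:

\begin{corollary}
An immersion (respectively an embedding) of a closed manifold in Euclidean space
is regularly homotopic (respectively isotopic) to one with flat normal bundle if
and only if its normal bundle is associated with a representation
$\pi_1(M)\to O(m)$. Every such representation occurs as the normal holonomy.
\end{corollary}

\noindent
For example, a closed orientable surface in $\R^4$, however knotted, is isotopic
to one with flat normal bundle and any given holonomy in $SO(2)$. Indeed, its
normal bundle and every flat $SO(2)$-bundle over it are trivial.

By the theorem of Hirsch \cite{Hirsch}, a vector bundle $E$ of rank $m\ge1$ is
the normal bundle of an immersion of $M^n$ in $\R^{n+m}$ if and only if
$TM\oplus E$ is trivial. After adding enough trivial summands to $E$, the
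immersion can be perturbed to an embedding. This determines the manifolds which
occur.

\begin{corollary}
A closed manifold $M^n$ has an immersion with flat normal bundle in $\R^{n+m}$
if and only if $TM\oplus E$ is trivial for some flat orthogonal bundle $E$ of
rank $m$. It has an embedding with flat normal bundle in some Euclidean space if
and only if this holds for some $m$.
\end{corollary}

\noindent
The condition holds for all spherical space forms and all closed flat manifolds.
In these cases $E_0=TM\oplus\R$ is flat with finite holonomy. Its rational
Pontryagin classes vanish, so some multiple $lE_0$ is stably trivial, and we may
take for $E$ the sum of $(l-1)E_0$ and a trivial bundle. The holonomy cannot be
avoided here. The standard lens space $S^5/\Z_5$ has $p_1\ne0$ and carries no
nontrivial real line bundle. It therefore embeds with flat normal bundle,
although the normal bundle of an immersion of it is never trivial, nor even a
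sum of line bundles.

\subsection*{Remark.}
The normal connection is conformally invariant, so by stereographic projection
Theorem~\ref{main} holds also for immersions in spheres and in hyperbolic
spaces. At the exponent $1/2$ itself the construction gives a sequence which is
bounded in $C^{1,1/2}$, and we do not know whether convergence in that norm can
be achieved. Finally, the metrics induced by the $f_i$ converge uniformly to that
of $f$, but they are not prescribed. Our method does not decide the isometric
problem, for instance whether hyperbolic space has an isometric immersion with
flat normal bundle in some Euclidean space.

\end{document}
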